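\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{qst}{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GA}{\mathrm{GA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Wh}{\mathrm{Wh}}
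\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The stable Cremona group]{Normal subgroups and Whitehead torsion in the stable Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E07, 14R10, 19B28, 20E32}
\keywords{Cremona groups, simple groups, Whitehead torsion}

\begin{abstract}
Cremona groups of finite rank have many non-abelian proper quotients. We show that none of these survives when variables may be added. For any variety $X$ over any field $k$, the union of the groups $\Bir(X\times\A^n)$ has a smallest non-trivial normal subgroup, and this subgroup is simple. For the stable Cremona group it is the commutator subgroup, and each of its elements is a product of at most $24$ conjugates of any given non-trivial transformation and its inverse. We then attach a Whitehead torsion to each Cremona transformation, and use it to split a Whitehead group of Galois permutation lattices off the abelianisation. Unless $k$ is separably closed or real closed, this gives infinitely many independent classes on which the invariant of Lin and Shinder vanishes. As applications, we obtain a restriction on normal subgroups in finite rank and a simplicity theorem for polynomial automorphisms.
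\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A basic way to study a transformation group is through its normal subgroups. For the Cremona group $\Cr_n(k)=\Bir(\A^n_k)$ this problem goes back to Enriques, who asked whether $\Cr_2(\C)$ is simple. Cantat and Lamy \cite{CL} showed that it is not, and Lonjou \cite{Lonjou} extended their result to all fields. Blanc, Lamy and Zimmermann \cite{BLZ} treated $n\geq 3$ over subfields of $\C$. For $n\geq4$, Blanc, Schneider and Yasinsky \cite{BSY} proved that every group of cardinality at most $|\C|$ is a quotient of $\Cr_n(\C)$. One therefore cannot expect a list of the normal subgroups in a fixed rank.

For matrix groups, algebraic $K$-theory deals with a similar difficulty by stabilising. The group $\GL_2(\Z)$ has a wild collection of normal subgroups, but Bass \cite{Bass64} classified those of $\bigcup_n\GL_n(R)$ for every ring $R$, in terms of ideals and their groups $K_1$. Cremona groups can be stabilised in the same way. The maps $f\mapsto f\times\id_{\A^1}$ define the \emph{stable Cremona group}
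\[
\Cr_\infty(k)=\bigcup_{n\geq1}\Cr_n(k),
\]
which is the natural setting for questions of stable conjugacy (see \cite{Popov}). The motivic invariant of Lin and Shinder \cite{LS} is compatible with these inclusions. It compares the birational types of the divisors that a map creates with those of the divisors that it contracts. Their examples show that $\Cr_\infty(k)$ need not be perfect.

This paper is concerned with the stable form of the problem of Enriques.

\begin{qst}\label{qst:main}
What are the normal subgroups of $\Cr_\infty(k)$?
\end{qst}

Our first theorem holds for any variety $X$. Put $\Bir_\infty(X)=\bigcup_n\Bir(X\times\A^n)$, and let $E(X)$ be the normal closure in this group of the translation $t_1\mapsto t_1+1$.

\begin{maintheorem}\label{main:simple}
Let $X$ be a variety over a field $k$. Every non-trivial subgroup of $\Bir_\infty(X)$ which is normalised by $E(X)$ contains $E(X)$. In particular, $E(X)$ is a simple group, and it is the smallest non-trivial normal subgroup of $\Bir_\infty(X)$.
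\end{maintheorem}

Write $E(k)$ for this group when $X=\operatorname{Spec}k$. In this case the quotient is abelian, and simplicity holds with a bound that is independent of the field, the degrees and the number of variables.

\begin{maintheorem}\label{main:commutator}
Let $k$ be any field.
\begin{enumerate}
\item The group $E(k)$ is the commutator subgroup of $\Cr_\infty(k)$. The non-trivial normal subgroups of $\Cr_\infty(k)$ are exactly the preimages of the subgroups of $\Cr_\infty(k)^{\ab}$.
\item If $g\in\Cr_\infty(k)$ is not the identity, every element of $E(k)$ is a product of at most $24$ conjugates of $g^{\pm1}$ by elements of $E(k)$.
\item Every element of $E(k)$ is a product of at most six involutions of $\Cr_\infty(k)$.
\end{enumerate}
\end{maintheorem}

This answers Question \ref{qst:main} in the sense in which Bass's theorem answers it for matrices, with $\Cr_\infty(k)^{\ab}$ in the role of $K_1$. The proofs combine a commutator argument, familiar for maps preserving a pencil in the plane \cite{Gizatullin}, with the displacement technique for groups of diffeomorphisms \cite{BIP}.

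We next construct an analogue of the determinant. Let $\Wh(k)$ be the group of isomorphisms between permutation lattices for the absolute Galois group of $k$, taken modulo bijections of bases (Definition \ref{defn:Wh}). A birational map identifies the units on two open subsets of affine space, and so determines a class in $\Wh(k)$.

\begin{maintheorem}\label{main:torsion}
For every field $k$ there is a split surjective homomorphism
\[
\tau\colon\Cr_\infty(k)^{\ab}\longrightarrow\Wh(k).
\]
\end{maintheorem}

Lattices of units are a classical tool in the birational geometry of tori \cite{CTS}, where one uses their isomorphism classes. The torsion $\tau$ records the isomorphism itself. It can therefore be non-zero on an automorphism of a dense open subset, whereas the invariant of \cite{LS} vanishes on all such maps.

\begin{maintheorem}\label{main:rank}
Suppose that $k$ is neither separably closed nor real closed. There are Cremona transformations $f_1,f_2,\dots$ over $k$, each restricting to an automorphism of a dense open subset, whose classes in $\Cr_\infty(k)^{\ab}\otimes\Q$ are linearly independent. In particular, no $f_i$ becomes a product of commutators, de Jonqui\`eres maps and elements of finite order after variables are added.
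\end{maintheorem}

We do not compute the whole of $\Cr_\infty(k)^{\ab}$. In particular $\Wh(k)=0$ for separably closed $k$, so over such fields our contribution is confined to the normal subgroup structure.

\medskip
\noindent\textbf{Applications to finite rank and to affine space.} The arguments behind Theorems \ref{main:simple} and \ref{main:commutator} use few extra variables. We deduce that no homomorphism from $\Cr_n(k)$ with non-trivial kernel and non-abelian image extends to $\Cr_{2n}(k)$ (Corollary \ref{cor:noextension}).

They also apply to the group $\GA_\infty(k)=\bigcup_n\Aut(\A^n_k)$. Danilov \cite{Danilov} showed that the plane automorphisms of Jacobian one do not form a simple group. In higher dimension, Lewis \cite{Lewis} determined the normal closures of several families of automorphisms. Stably we have the following.

\begin{maintheorem}\label{main:affine}
The commutator subgroup of $\GA_\infty(k)$ is simple if and only if $k$ is infinite. In that case it lies in every non-trivial normal subgroup, and it is the subgroup generated by all $\mathbb{G}_a$-actions on affine spaces.
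\end{maintheorem}

\subsection{Outline of the paper}
Section \ref{sec:prelims} collects facts about translations and swaps of coordinates. In Section \ref{sec:normal} we prove Theorems \ref{main:simple} and \ref{main:commutator}. The methods of these two sections are group-theoretic.

Section \ref{sec:torsion} constructs $\tau$ and proves Theorem \ref{main:torsion}, using quasi-trivial tori. Section \ref{sec:examples} extracts real numbers from $\tau$, computes an example and proves Theorem \ref{main:rank}. It uses Galois theory and the $K$-theory of group rings. Section \ref{sec:applications} contains the two applications. Resolution of singularities is not used anywhere.

\subsection{Notation and conventions}
\begin{itemize}
\item The field $k$ is arbitrary, $k^s$ is a separable closure and $\Gamma=\mathrm{Gal}(k^s/k)$.
\item A \emph{variety} is an integral separated scheme of finite type over $k$.
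\item The coordinates on $\A^n$ are $t_1,\dots,t_n$. A map given by a formula in some of the coordinates fixes all the others.
\item Commutators are $[a,b]=aba^{-1}b^{-1}$.
\item A \emph{$\Gamma$-set} is a finite set $S$ with a continuous action of $\Gamma$, and $\Z[S]$ is its permutation lattice.
\item A \emph{de Jonqui\`eres map} is an element of $\PGL_{m+1}(F)$ acting on $m$ of the coordinates, where $F$ is the field of rational functions in the others.
\end{itemize}

\section{Preliminaries}\label{sec:prelims}
\subsection{Translations}
Fix a variety $X$ and write $E=E(X)$.

\begin{defn}
For a finite set $I$ of positive integers, put $F_I=k(X)(t_j:j\notin I)$. The affine group $F_I^{\,I}\rtimes\GL_I(F_I)$ acts on the coordinates $(t_i)_{i\in I}$, which makes it a subgroup of $\Bir_\infty(X)$. A \emph{translation} is an element of one of the subgroups $F_I^{\,I}$. For $b\in F_{\{i\}}$ we write $e_i(b)$ for the translation $t_i\mapsto t_i+b$.
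\end{defn}

Thus $E$ is the normal closure of $e_1(1)$.

\begin{lem}\label{lem:translations}
The group $E$ contains $F_I^{\,I}\rtimes\SL_I(F_I)$ for every $I$. Every non-trivial translation is conjugate to $e_1(1)$ by an element of $E$.
\end{lem}
\begin{proof}
For $b\neq0$, the map $t_i\mapsto bt_i$ conjugates $e_i(1)$ to $e_i(b)$, and a permutation of the coordinates conjugates $e_1(1)$ to $e_i(1)$. So $E$ contains every $e_i(b)$. The group $F_I^{\,I}\rtimes\SL_I(F_I)$ is generated by the maps $e_i(b)$ and $e_i(bt_j)$, with $i\neq j$ in $I$ and $b\in F_I$. This proves the first claim.

Let $v\in F_I^{\,I}$ be non-zero. Choose $m>1$ outside $I$ such that $t_m$ does not occur in $v$, and regard $v$ as a vector indexed by $J=I\cup\{m\}$. Since $|J|\geq2$, the group $\SL_J(F_J)$ is transitive on non-zero vectors. Hence the translation by $v$ is conjugate to $e_m(1)$ in $E$. An element of $\SL_{\{1,m\}}(k)$ conjugates $e_m(1)$ to $e_1(1)$.
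\end{proof}

\begin{lem}\label{lem:fusion}
Every conjugate of $e_1(1)$ in $\Bir_\infty(X)$ is a conjugate of $e_1(1)$ by an element of $E$.
\end{lem}
\begin{proof}
Let $h\in\Bir(X\times\A^n)$ and take $m>n$. By Lemma \ref{lem:translations} we can write $e_1(1)=u\,e_m(1)\,u^{-1}$ with $u\in E$. As $h$ commutes with $e_m(1)$, we have
\[
h\,e_1(1)\,h^{-1}=(huh^{-1})\,e_m(1)\,(huh^{-1})^{-1}=[h,u]\,e_1(1)\,[h,u]^{-1}.
\]
The commutator $[h,u]$ lies in $E$ because $E$ is normal.
\end{proof}

\subsection{Swaps}
In this subsection $X=\operatorname{Spec}k$.

\begin{defn}
The \emph{signed swap} $w_n\in\SL_{2n}(k)$ is the automorphism $(x,y)\mapsto(-y,x)$ of $\A^n\times\A^n$.
\end{defn}

For $f\in\Cr_n(k)$, substitution gives
\begin{equation}\label{eq:swap}
w_n(f\times\id)w_n^{-1}=\id\times f,\qquad [f\times\id,w_n]=f\times f^{-1}.
\end{equation}
Both identities also hold for the unsigned swap $(x,y)\mapsto(y,x)$, which moreover conjugates $w_n$ to $w_n^{-1}$.

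\begin{lem}\label{lem:swap}
In $\Cr_\infty(k)$, the map $w_n$ is a product of at most two conjugates of $e_1(1)$.
\end{lem}
\begin{proof}
In characteristic $2$, use the coordinates $z=x+y$ and $y$. Then $w_n$ is the translation $(z,y)\mapsto(z,y+z)$. In other characteristics, the matrix
\[
\begin{pmatrix}1&-2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}=\begin{pmatrix}-1&-2\\1&1\end{pmatrix}
\]
is not scalar and has characteristic polynomial $T^2+1$. It is therefore conjugate in $\GL_2(k)$ to $w_1$. Tensoring with the identity of $k^n$ shows that $w_n$ is conjugate to the product of the translations $(x,y)\mapsto(x-2y,y)$ and $(x,y)\mapsto(x,y+x)$. In either case we conclude by Lemma \ref{lem:translations}.
\end{proof}

\section{Normal subgroups}\label{sec:normal}
In this section we first produce a translation from an arbitrary birational map. We then produce all commutators from translations.

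\subsection{The smallest normal subgroup}

\begin{lem}\label{lem:produce}
Let $g\in\Bir(X\times\A^n)$ be different from the identity. There are rational functions $a$ and $b\neq0$ on $X\times\A^n$ such that
\[
e_{n+1}(b)=g^{-1}\cdot e_{n+1}(a)\,g\,e_{n+1}(a)^{-1}.
\]
\end{lem}
\begin{proof}
Choose $a$ with $a\circ g\neq a$. We have $g^{-1}e_{n+1}(a)g=e_{n+1}(a\circ g)$, so we may take $b=a\circ g-a$.
\end{proof}

\begin{cor}\label{cor:two}
Let $g\in\Bir_\infty(X)$ be different from the identity. Every conjugate of $e_1(1)$ in $\Bir_\infty(X)$ is a product of two conjugates of $g^{\pm1}$ by elements of $E(X)$.
\end{cor}
\begin{proof}
This holds for the translation $e_{n+1}(b)$ of Lemma \ref{lem:produce}. By Lemmas \ref{lem:translations} and \ref{lem:fusion}, every conjugate of $e_1(1)$ is conjugate to $e_{n+1}(b)$ by an element of $E(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:simple}]
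Let $N$ be a non-trivial subgroup normalised by $E(X)$. By Corollary \ref{cor:two}, it contains all conjugates of $e_1(1)$, and these generate $E(X)$. The remaining assertions are the cases where $N$ is normal in $E(X)$ or in $\Bir_\infty(X)$.
\end{proof}

\subsection{The commutator subgroup}
We now take $X=\operatorname{Spec}k$. The telescoping identity in the next proof is the one used for displaceable subgroups in \cite{BIP}.

\begin{prop}\label{prop:six}
Every element of the commutator subgroup of $\Cr_\infty(k)$ is a product of six conjugates of signed swaps. It is also a product of six conjugates of unsigned swaps.
\end{prop}
\begin{proof}
Let $h=[a_1,b_1]\cdots[a_m,b_m]$ with $m\geq1$ and all $a_i,b_i\in\Cr_n(k)$. Put $r=4m$ and
\[
(g_1,\dots,g_r)=(a_1,b_1,a_1^{-1},b_1^{-1},\dots,a_m,b_m,a_m^{-1},b_m^{-1}),
\]
so that $h=g_1\cdots g_r$. We work on $(\A^n)^{r+1}$, with blocks of coordinates numbered $0,\dots,r$.

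A cyclic permutation of the blocks is a product of two involutions, each of which is a product of disjoint transpositions. Replace every transposition by a signed swap. Each involution then becomes a conjugate of some $w_N$, and their product permutes the blocks cyclically up to sign. After conjugating by sign changes of the blocks, we obtain a map
\[
\phi(x_0,\dots,x_r)=(\pm x_r,x_0,\dots,x_{r-1})
\]
which is a product of two conjugates of signed swaps.

Set $p_i=g_{i+1}\cdots g_r$, so that $p_0=h$, $p_r=\id$ and $p_ip_{i-1}^{-1}=g_i^{-1}$. Let $\psi=p_0\times\dots\times p_r$. Since $p_r=\id$, we have $\phi\psi\phi^{-1}=\id\times p_0\times\dots\times p_{r-1}$ for either sign. Therefore $[\psi,\phi]=h\times g_1^{-1}\times\dots\times g_r^{-1}$, and in $\Cr_\infty(k)$ we obtain
\[
h=[\psi,\phi]\cdot(\id\times g_1\times\dots\times g_r).
\]
The first factor is a product of two conjugates of $\phi^{\pm1}$, hence of four conjugates of signed swaps. A permutation of the blocks conjugates the second factor to $f\times f^{-1}$, where $f=a_1\times b_1\times\dots\times a_m\times b_m$. By \eqref{eq:swap} it is a product of two conjugates of signed swaps. Omitting all signs proves the second claim.
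\end{proof}

\begin{proof}[Proof of Theorem \ref{main:commutator}]
Let $f,g\in\Cr_n(k)$. Since $w_n\in E(k)$, equation \eqref{eq:swap} shows that $f$ is congruent modulo $E(k)$ to $\id\times f$, which commutes with $g\times\id$. So $\Cr_\infty(k)/E(k)$ is abelian. Conversely, the commutator subgroup is normal and non-trivial, so it contains $E(k)$ by Theorem \ref{main:simple}. The same theorem now gives the rest of (1).

By Proposition \ref{prop:six} and Lemma \ref{lem:swap}, each element of $E(k)$ is a product of at most $12$ conjugates of $e_1(1)$. Part (2) follows from Corollary \ref{cor:two}. Part (3) is the unsigned case of Proposition \ref{prop:six}.
\end{proof}

\begin{cor}\label{cor:jonquieres}
Linear maps and de Jonqui\`eres maps lie in $E(k)$.
\end{cor}
\begin{proof}
Let $a\in F_{\{i\}}^\times$, and let $t_j$ be another variable which does not occur in $a$. Then $t_i\mapsto at_i$ is the commutator of $t_i\mapsto t_jt_i$ and $t_j\mapsto at_j$, so it lies in $E(k)$. For a field $F$, the group $\PGL_{m+1}(F)$ is generated by such scalings together with the transvections, and each transvection is conjugate to a translation.
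\end{proof}

\begin{rem}
The group $E(k)$ is thus the normal closure of the de Jonqui\`eres maps. We do not know whether they generate it without taking conjugates.
\end{rem}

\section{The Whitehead torsion of a Cremona transformation}\label{sec:torsion}
\subsection{The group $\Wh(k)$}
The following definition is modelled on the Whitehead group of a group ring \cite{Milnor}, with permutation lattices in place of based free modules.

\begin{defn}\label{defn:Wh}
The abelian group $\Wh(k)$ has a generator $[S,\alpha,S']$ for each pair of $\Gamma$-sets $S,S'$ and each $\Gamma$-equivariant isomorphism $\alpha\colon\Z[S]\to\Z[S']$. The relations are:
\begin{enumerate}
\item $[S,\alpha,S']+[S',\beta,S'']=[S,\beta\alpha,S'']$;
\item $[S,\alpha,S']+[T,\beta,T']=[S\sqcup T,\alpha\oplus\beta,S'\sqcup T']$;
\item $[S,\alpha,S']=0$ if $\alpha$ is induced by a bijection $S\to S'$.
\end{enumerate}
We write $[\alpha]$ when the $\Gamma$-sets are understood.
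\end{defn}

\begin{lem}\label{lem:triangular}
Let $\gamma\colon\Z[S]\oplus\Z[T]\to\Z[S']\oplus\Z[T']$ be equivariant and block upper triangular, with isomorphisms $\alpha$ and $\beta$ on the diagonal. Then $[\gamma]=[\alpha]+[\beta]$.
\end{lem}
\begin{proof}
By relations (1) and (2), we may compose with $(\alpha\oplus\beta)^{-1}$ and assume that $\gamma$ is an elementary block matrix $\epsilon_{12}(\lambda)$, where $\lambda\colon\Z[T]\to\Z[S]$. Adding the identity of a third summand $\Z[T]$ does not change its class. We then have $\epsilon_{12}(\lambda)=[\epsilon_{13}(\lambda),\epsilon_{32}(\id)]$, and commutators have class zero by relation (1).
\end{proof}

\subsection{Construction of the torsion}
For a dense open subset $U\subseteq\A^n_k$, let $S_U$ be the $\Gamma$-set of prime divisors of $\A^n_{k^s}$ which do not meet $U_{k^s}$. Since $k^s[t_1,\dots,t_n]$ is factorial, taking divisors gives an equivariant isomorphism
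\[
\mathcal{O}(U_{k^s})^\times/(k^s)^\times\cong\Z[S_U].
\]

\begin{defn}
Let $f\in\Cr_n(k)$ restrict to an isomorphism $U\to V$ between dense open subsets. Let $f_*\colon\Z[S_U]\to\Z[S_V]$ be the isomorphism given on units by $u\mapsto u\circ f^{-1}$. The \emph{Whitehead torsion} of $f$ is
\[
\tau(f)=[S_U,f_*,S_V]\in\Wh(k).
\]
\end{defn}

\begin{prop}\label{prop:tau}
The class $\tau(f)$ does not depend on $U$, and $\tau$ defines a homomorphism $\Cr_\infty(k)\to\Wh(k)$.
\end{prop}
\begin{proof}
For independence it suffices to compare $U$ with a dense open subset $U'\subseteq U$. Put $V'=f(U')$. Then $S_{U'}=S_U\sqcup T$ and $S_{V'}=S_V\sqcup T'$, where $T$ consists of the prime divisors of $U_{k^s}$ that miss $U'_{k^s}$, and similarly for $T'$. The isomorphism $U\to V$ induces an equivariant bijection $T\to T'$ and preserves orders of vanishing along corresponding divisors. Hence $f_*\colon\Z[S_{U'}]\to\Z[S_{V'}]$ is block upper triangular. Its diagonal blocks are the map $\Z[S_U]\to\Z[S_V]$ and this bijection. Lemma \ref{lem:triangular} and relation (3) show that the two classes agree.

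Given $f,g\in\Cr_n(k)$, we may shrink $U$ so that $g$ is an open immersion on $f(U)$. Then $(gf)_*=g_*f_*$, and relation (1) gives $\tau(gf)=\tau(g)+\tau(f)$. Finally, $S_{U\times\A^1}=S_U$ and $(f\times\id)_*=f_*$, so $\tau(f\times\id)=\tau(f)$.
\end{proof}

\subsection{The realisation theorem}
A $\Gamma$-set $S$ corresponds to an \'etale $k$-algebra. Let $\A_S$ be the affine space underlying this algebra, and let $R_S\subseteq\A_S$ be its torus of units. Over $k^s$, the space $\A_S$ has coordinates indexed by $S$, and $R_S$ is the complement of the coordinate hyperplanes. Its character lattice is $\Z[S]$, which is also its lattice of units modulo constants.

\begin{proof}[Proof of Theorem \ref{main:torsion}]
We construct a section of $\tau$. Let $\alpha\colon\Z[S]\to\Z[S']$ be an equivariant isomorphism, and put $n=|S|=|S'|$. There is a unique isomorphism of $k$-tori $R_S\to R_{S'}$ whose pullback on characters is $\alpha^{-1}$. Choosing $k$-bases of the two algebras turns it into an element $f_\alpha\in\Cr_n(k)$, and by construction $\tau(f_\alpha)=[\alpha]$.

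A change of bases composes $f_\alpha$ with linear maps. By Corollary \ref{cor:jonquieres}, the class of $f_\alpha$ in $\Cr_\infty(k)^{\ab}$ therefore depends only on $\alpha$. It remains to check the relations of Definition \ref{defn:Wh}. With compatible bases we have $f_{\beta\alpha}=f_\beta f_\alpha$, which gives (1). We have $f_{\alpha\oplus\beta}=(f_\alpha\times\id)(\id\times f_\beta)$, and the last factor is conjugate to $f_\beta$, which gives (2). If $\alpha$ comes from a bijection, then $f_\alpha$ comes from an isomorphism of algebras and is linear, which gives (3).
\end{proof}

\section{Computations of the torsion}\label{sec:examples}
\subsection{Real-valued characters}
As for Reidemeister torsion, we obtain numbers from $\Wh(k)$ by choosing a unitary representation.

\begin{defn}
Let $\rho$ be a continuous unitary representation of $\Gamma$ on a finite-dimensional complex vector space $W$. Give $\C[S]$ the inner product for which $S$ is orthonormal, and give $\Hom_\Gamma(W,\C[S])$ the induced inner product. Set
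\[
\lambda_\rho[S,\alpha,S']=\log\bigl|\det\bigl(\alpha\colon\Hom_\Gamma(W,\C[S])\to\Hom_\Gamma(W,\C[S'])\bigr)\bigr|,
\]
where the determinant is taken in orthonormal bases.
\end{defn}

This number is additive under composition and direct sums, and bijections act by isometries. So $\lambda_\rho$ is a homomorphism $\Wh(k)\to\R$.

Let $G$ be a finite quotient of $\Gamma$, and let $S$ be a disjoint union of $m$ copies of $G$. A matrix $u\in\GL_m(\Z[G])$ acts on $\Z[S]$ by right multiplication. If $\rho$ factors through $G$, the identification of $\Hom_G(W,\C[G])$ with the dual of $W$ gives
\begin{equation}\label{eq:lambda}
\lambda_\rho[S,u,S]=\log|\det\rho(u)|.
\end{equation}

\begin{ex}
Let $L/k$ be a cyclic extension of degree $5$, with generator $\sigma$ of its Galois group. The element $u=\sigma+\sigma^{-1}-1$ of the integral group ring has inverse $\sigma^2+\sigma^{-2}-1$. Hence the formula
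\[
f(z)=\frac{\sigma(z)\,\sigma^{-1}(z)}{z}
\]
defines a birational self-map of the affine space $\A^5_k$ underlying $L$. It is an automorphism of the torus of units, and $f_*=u^{-1}$. For the character $\rho(\sigma)=\exp(2\pi i/5)$ we find
\[
\lambda_\rho(\tau(f))=-\log|2\cos(2\pi/5)-1|=\log\frac{3+\sqrt5}{2}.
\]
So $f$ has infinite order in $\Cr_\infty(k)^{\ab}$. This example is available over $\Q$ and over every finite field.
\end{ex}

For a finite group $G$, let $r(G)$ be the number of its conjugacy classes up to inversion, and let $q(G)$ be the number of its conjugacy classes of cyclic subgroups.

\begin{thm}[Bass \cite{Bass66}; see also {\cite[\S6]{Milnor}}]\label{thm:bass}
The group $K_1(\Z[G])$ is finitely generated of rank $r(G)-q(G)$. The homomorphism $u\mapsto(\det\rho(u))_\rho$, where $\rho$ runs over the irreducible complex representations of $G$, has finite kernel.
\end{thm}

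\begin{cor}\label{cor:rank}
For every finite quotient $G$ of $\Gamma$, the classes of the form $[S,\alpha,S]$ span a subspace of $\Wh(k)\otimes\Q$ of dimension at least $r(G)-q(G)$.
\end{cor}
\begin{proof}
For fixed $u$, the numbers $\det\rho(u)$ are algebraic integers and are permuted by Galois conjugation. If all have absolute value $1$, they are roots of unity by Kronecker's theorem, and $u$ is torsion in $K_1(\Z[G])$ by Theorem \ref{thm:bass}. So the vectors $(\log|\det\rho(u)|)_\rho$ form a group of rank $r(G)-q(G)$. Now apply \eqref{eq:lambda}.
\end{proof}

\subsection{Finite quotients of absolute Galois groups}
By the Artin--Schreier theorem, $\Gamma$ is finite exactly when $k$ is separably closed or real closed, and the open subgroup of $\Gamma$ fixing $\sqrt{-1}$ is torsion-free. Below, $\langle\sigma\rangle$ denotes the closed subgroup generated by $\sigma$.

\begin{lem}\label{lem:galois}
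Suppose that $\Gamma$ is infinite. There are a prime $\ell$ and an element $\sigma\in\Gamma$ with $\langle\sigma\rangle\cong\Z_\ell$, such that the group
\[
J=\{j\in\Z_\ell^\times:\sigma^j\text{ is conjugate to }\sigma\text{ in }\Gamma\}
\]
is finite.
\end{lem}
\begin{proof}
Since $\Gamma$ has a non-trivial torsion-free open subgroup, it contains some $\langle\sigma\rangle\cong\Z_\ell$. Let $\chi\colon\Gamma\to\Z_\ell^\times$ be the cyclotomic character if $\ell\neq\operatorname{char}k$, and the trivial character otherwise. If $\chi$ has infinite image, choose $\sigma$ instead in a Sylow $\ell$-subgroup, with $\chi(\sigma)$ of infinite order. Then $\chi$ is injective on $\langle\sigma\rangle\cong\Z_\ell$, so $J=\{1\}$.

Otherwise $\ker\chi$ is open, and after replacing $\sigma$ by a power we may assume that $\sigma\in\ker\chi$. The group $J$ is the image in $\Z_\ell^\times$ of the normaliser $N$ of $\langle\sigma\rangle$. Suppose that $J$ is infinite. Then $N\cap\ker\chi$ also has infinite image. So a Sylow $\ell$-subgroup of $N\cap\ker\chi$ contains an element $\eta$ with $\eta\sigma\eta^{-1}=\sigma^j$, where $j$ has infinite order. Necessarily $j\equiv1\pmod\ell$.

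The group $\langle\eta\rangle\cong\Z_\ell$ acts faithfully on $\langle\sigma\rangle$, so these two subgroups meet trivially. They generate a closed subgroup $H=\langle\sigma\rangle\rtimes\langle\eta\rangle$ with
\[
H^{\ab}\cong\Z_\ell/(j-1)\times\Z_\ell,
\]
where the first factor is finite and non-zero. On the other hand, the fixed field of $H$ either contains all $\ell$-power roots of unity or has characteristic $\ell$. By Kummer theory or Artin--Schreier--Witt theory, the group of continuous homomorphisms $H\to\Q_\ell/\Z_\ell$ is divisible. This contradicts the computation of $H^{\ab}$.
\end{proof}

\begin{cor}\label{cor:unbounded}
If $\Gamma$ is infinite, then $r(G)-q(G)$ is unbounded as $G$ runs over the finite quotients of $\Gamma$.
\end{cor}
\begin{proof}
Take $\sigma$ as in Lemma \ref{lem:galois}. For a finite quotient $G$, let $J_G$ be the open subgroup of those $j\in\Z_\ell^\times$ for which $\sigma^j$ and $\sigma$ are conjugate in $G$. The groups $\pm J_G$ form a decreasing directed family, and by compactness their intersection is the finite group $\pm J$. Their indices in $\Z_\ell^\times$ are therefore unbounded.

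The generators of the image of $\langle\sigma\rangle$ in $G$ account for $[\Z_\ell^\times:\pm J_G]$ of the classes counted by $r(G)$, and for one of those counted by $q(G)$. Every other class of cyclic subgroups contributes at least one to $r(G)$. Thus $r(G)-q(G)\geq[\Z_\ell^\times:\pm J_G]-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:rank}]
By Corollaries \ref{cor:rank} and \ref{cor:unbounded}, there are classes $[S_i,\alpha_i,S_i]$, for $i\geq1$, which are linearly independent in $\Wh(k)\otimes\Q$. Define $f_i=f_{\alpha_i}$ as in the proof of Theorem \ref{main:torsion}, using the same basis on the source and target. Then $f_i$ is an automorphism of the open torus $R_{S_i}$. The classes $\tau(f_i)$ are independent, and hence so are the classes of the $f_i$ in $\Cr_\infty(k)^{\ab}\otimes\Q$. Commutators and elements of finite order vanish in this vector space, as do de Jonqui\`eres maps by Corollary \ref{cor:jonquieres}.
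\end{proof}

\begin{rem}
The characters $\lambda_\rho$ vanish for the fields excluded from Theorem \ref{main:rank}. If $\Gamma$ is trivial then $\Wh(k)=0$, since $\GL_n(\Z)$ is generated by elementary and permutation matrices. If $|\Gamma|=2$, then $\Z[S]\cong\Z[S']$ forces $S\cong S'$, and an automorphism of $\Z[S]$ has determinant $\pm1$ on each eigenlattice.
\end{rem}

\section{Applications}\label{sec:applications}
\subsection{Cremona groups of finite rank}

\begin{thm}\label{thm:finite}
Let $m\geq2n\geq2$, and let $N$ be a normal subgroup of $\Cr_m(k)$ which meets $\Cr_{m-1}(k)$ non-trivially. Then $N$ contains the commutator subgroup of $\Cr_n(k)$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:produce}, the group $N$ contains some $e_m(b)$ with $b\neq0$. Conjugating by scalings and permutations of the first $m$ coordinates shows that it contains every $e_i(c)$ lying in $\Cr_m(k)$. In particular $N$ contains $\SL_m(k)$, and hence $w_n$. By \eqref{eq:swap}, any two elements of $\Cr_n(k)$ commute modulo $N$.
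\end{proof}

\begin{cor}\label{cor:noextension}
A homomorphism from $\Cr_n(k)$ with non-trivial kernel and non-abelian image does not extend to $\Cr_{2n}(k)$, even after enlarging its target.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:finite} with $m=2n$ to the kernel of an extension.
\end{proof}

This applies to every non-abelian proper quotient constructed in \cite{CL,Lonjou,BLZ,BSY}.

\subsection{Polynomial automorphisms}
For polynomial maps we cannot divide by $b$ in order to pass from $e_i(b)$ to $e_i(1)$. Following the method of \cite{Bass64} for matrices, we attach an ideal to each normal subgroup instead.

\begin{lem}\label{lem:level}
Let $k$ be infinite. A non-trivial normal subgroup $N$ of $\GA_\infty(k)$ contains $e_i(b)$ for every polynomial $b$ not involving $t_i$.
\end{lem}
\begin{proof}
Let $\mathfrak{a}\subseteq k[t_1,t_2,\dots]$ be the set of $b$ such that $e_i(b)\in N$, where $t_i$ does not occur in $b$. Permuting coordinates shows that the choice of $i$ is irrelevant. The set $\mathfrak{a}$ is an additive group. It is an ideal because
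\[
[e_j(ct_i),e_i(b)]=e_j(bc)
\]
whenever $t_i$ and $t_j$ are distinct variables occurring in neither $b$ nor $c$. Conjugating by constant translations shows that $\mathfrak{a}$ is stable under them.

Lemma \ref{lem:produce}, with $a$ a coordinate function, provides a non-zero $b\in\mathfrak{a}$, say in the variables $t_1,\dots,t_n$. Since $k^n$ is Zariski dense in $\A^n_{\bar k}$, the polynomials $b(t+v)$ for $v\in k^n$ have no common zero over $\bar k$. By the Nullstellensatz, $\mathfrak{a}$ is the unit ideal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:affine}]
Let $D$ be the commutator subgroup of $\GA_\infty(k)$, and let $(\mu_s)$ be a $\mathbb{G}_a$-action on $\A^n$. Define $\Psi\in\Aut(\A^{n+1})$ by $\Psi(x,s)=(\mu_s(x),s)$. For $c\in k$ we have
\[
[\Psi,e_{n+1}(c)]=\mu_c\times\id.
\]
So the subgroup generated by $\mathbb{G}_a$-actions is a non-trivial normal subgroup contained in $D$. In particular, $D$ contains every $e_i(b)$ with $b$ a polynomial.

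Suppose that $k$ is infinite. By Lemma \ref{lem:level}, a non-trivial normal subgroup contains all the $w_n$, and therefore contains $D$ by \eqref{eq:swap}. It follows that $D$ is generated by $\mathbb{G}_a$-actions. If $g,h\in\Aut(\A^n)$, then conjugating $g$ by $h$ has the same effect as conjugating it by $h\times h^{-1}$, which lies in $D$ by \eqref{eq:swap}. So every normal subgroup of $D$ is normal in $\GA_\infty(k)$, and $D$ is simple.

Suppose that $k=\mathbb{F}_q$. The elements of $D$ which fix all $k$-rational points form a normal subgroup. It contains $e_2(t_1^q-t_1)$ but not $e_1(1)$, so $D$ is not simple.
\end{proof}

\end{document}
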